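# Directed Reachability Is Not in Monadic NP for Graphs with a Built-in Linear Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monadic NP is the class of properties definable by existential set quantifiers followed by a first-order formula. In 1990 Ajtai and Fagin showed that $s$–$t$ reachability in directed graphs is not in this class, although the undirected version is. Their theorem admits sparse built-in relations, such as successor, but not a linear order. This paper shows that directed reachability is not in monadic NP with a built-in linear order. The result persists when we add arbitrary built-in relations whose tuples span $o(n)$ positions of the order. The proof turns a defining sentence into a small family of locally tested certificates, and uses a random graph with a hidden ordering to show that no such family exists.

## 1. Introduction

A monadic NP sentence guesses a fixed number of sets of vertices and checks them by a first-order formula. Monadic NP is a fragment of NP for which unconditional lower bounds can be proved. Such a bound is stronger when it survives *built-in relations*, which depend only on the number $n$ of vertices. A linear order is the basic example, since every machine receives its input in some order.

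Fagin [4] proved that connectivity is not in monadic NP. Fagin, Stockmeyer and Vardi [5] extended this to built-in relations of degree $(\log n)^{o(1)}$, and conjectured it for arbitrary built-in relations. Schwentick [13] proved it for degree $n^{o(1)}$ and, separately, for a linear order. Kreidler and Seese [9] treated built-in graphs that exclude a minor.

Less is known about reachability from a vertex $s$ to a vertex $t$. Kanellakis observed that the undirected version is in monadic NP (see [1]). Ajtai and Fagin [1] proved that the directed version is not, even with certain sparse built-in relations. Arora and Fagin [2] simplified the proof and enlarged the class of sparse relations. Marcinkowski [10] extended the bound to the positive first-order closure of monadic NP. To our knowledge, the case of a linear order has remained open. One obstacle is that connectivity is already hard on graphs of bounded degree, whereas directed reachability on such graphs is in monadic NP [1].

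This paper shows that directed reachability is not in monadic NP with a built-in linear order. We may also add any relations in which the entries of each tuple differ by $o(n)$. For instance, we may cut the universe into $\log n$ equal intervals and supply full arithmetic inside each.

As in [1], the hard graph is a long path with random backward edges. As in [13], we control the order by arranging the vertices in layers joined by bijections. Our layers are indexed by a fixed graph of large girth. A sentence then yields certificates resembling the locally checkable proofs of Göös and Suomela [7], except that one test reads entire layers. Such a test can compute a checksum, so the change of a single edge need not escape it.

We overcome this with a result on large sets of bijections, which may be useful elsewhere: most values of a typical member can be changed, provided that we may compensate at positions that come later in a random schedule. Its proof uses a fingerprint argument in the style of Kleitman and Winston [8].

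As a side result, we extend Schwentick's theorem on ordered connectivity to the same built-in relations. We do not settle the case of arbitrary built-in relations for either problem.

The paper is organized as follows. Section 2 describes monadic NP and proves a locality lemma. Section 3 translates sentences into certificates. Section 4 defines the random network and outlines the lower bound. Section 5 proves the result on bijections. Section 6 proves an inequality for the hidden digits of the network. Section 7 proves the main theorem and the side result, and Section 8 concludes.

## 2. Monadic NP, Built-in Relations and Locality

In this section we fix the logical notions. We write $[n]=\{1,\dots,n\}$.

**Definition 2.1** (Built-in relations and span). *Built-in relations* are a sequence $(\mathfrak B_n)$ of structures with universe $[n]$, over a fixed finite relational signature. The signature contains $<$, interpreted as the usual order. The *span* of $\mathfrak B_n$ is the largest difference between two entries of a tuple in a relation other than $<$. It is $0$ if there is no such tuple.

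An *input* on $[n]$ consists of $E\subseteq[n]^2$ and $s,t\in[n]$. A *monadic NP sentence* has the form $\exists X_1\dots\exists X_c\,\varphi$, where the $X_i$ are set variables and $\varphi$ is first-order. It *defines reachability at size $n$* if, for every input, it holds in $(\mathfrak B_n,E,s,t)$ exactly when there is a directed $E$-path from $s$ to $t$.

**Definition 2.2** (Frame). A *frame* $\Gamma$ is an undirected graph on $[k]$, with a designated node for each constant symbol. A *layout* of a structure on $\Gamma$ is a partition of its universe into nonempty intervals $J_1<\dots<J_k$ such that:

1. each constant lies in its designated interval;
2. any two entries of a tuple in a relation other than $<$ lie in intervals that are equal or adjacent in $\Gamma$.

The diameter of a set of nodes is always measured in the whole graph. The next lemma is a simple form of first-order locality [6].

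**Lemma 2.3** (Locality). *Let $\varphi$ be a first-order sentence of quantifier rank $q$, and let $\Gamma$ be a frame. On structures laid out on $\Gamma$, the sentence $\varphi$ is equivalent to a fixed Boolean combination of statements $\theta_1,\dots,\theta_r$. Each $\theta_i$ refers only to the intervals in a set $\Gamma_i$ of diameter at most $2^q$. The number $r$ depends only on $\varphi$ and $\Gamma$.*

*Proof.* Write $\forall$ as $\neg\exists\neg$. Replace each existential quantifier by a disjunction of $k$ quantifiers, each ranging over one interval. Every variable and constant now has an interval as its sort.

An order atom with arguments of different sorts has a fixed truth value. Any other atom with arguments of distinct nonadjacent sorts is false. Replace these atoms by their truth values.

Call a formula *$\ell$-local* if the sorts occurring in it form a set of diameter at most $\ell$. We show by induction that a formula of rank at most $i$ is equivalent to a Boolean combination of $2^i$-local formulas, with no new free variables. The remaining atoms are $1$-local.

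For $\exists y\,\psi$, write $\psi$ in disjunctive normal form over $2^i$-local formulas. Distribute the quantifier, and move outside it all conjuncts in which $y$ is not free. Every sort left under the quantifier is within distance $2^i$ of the sort of $y$. Hence the quantified formula is $2^{i+1}$-local. ∎

## 3. Networks and Certificates

In this section we introduce the graphs used in the proof and reduce definability to a covering problem.

Fix a positive integer $\rho$. A *base* is a finite $\Delta$-regular bipartite graph of girth greater than $4\rho+1$, where $\Delta\ge2$. We call its sides $V$ and $Y$, and put $N=|V|=|Y|$. Bases exist for all $\rho$ and $\Delta$: take the bipartite double cover of a $\Delta$-regular graph of large girth [3].

**Definition 3.1** (Network). Fix a base and a *width* $w$. The *fibre* of a node $g$ is $\{g\}\times[w]$. Elements of $V\times[w]$ are *rows*, and elements of $Y\times[w]$ are *columns*.

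1. A *connection* $\pi$ assigns to each base edge $vy$, with $v\in V$, a bijection $\pi_{vy}$ from the fibre of $v$ to the fibre of $y$. We write $\pi_v$ for the $\Delta$ bijections at $v$. The *columns of a row* $u$ are its $\Delta$ images.
2. A *wiring* $W$ is a set of directed edges, each going from $s$ or a column to $t$, a row or a column. Here $s,t$ are two new vertices.
3. The *network* $G(\pi,W)$ has the edges of $W$ and an edge from each row to each of its columns.

A network is *positive* if $t$ is reachable from $s$.

**Definition 3.2** (Certificate). A *test* consists of a set of base nodes of diameter at most $\rho$, called its *scope*, and an arbitrary condition on the bijections $\pi_{vy}$ with $v,y$ in the scope.

A *certificate* consists of a set of tests and a set $\mathcal W$ of wirings. It *covers* $G(\pi,W)$ if $\pi$ passes all its tests and $W\in\mathcal W$. We require every covered network to be positive.

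**Lemma 3.3** (Translation). *For every monadic NP sentence there are positive integers $\rho,b$ with the following property. Fix built-in relations of span $o(n)$, a base for $\rho$, and a positive integer $M$. Suppose that the sentence defines reachability at infinitely many sizes. Then, for infinitely many multiples $w$ of $M$, at most $2^{bNw}$ certificates suffice to cover all positive networks of width $w$.*

*Proof.* Let the sentence be $\exists X_1\dots\exists X_c\,\varphi$, with $\varphi$ of rank $q$. Put
$$\rho=2^q,\qquad b=14c(\rho+1)^2+1 .$$

Give each row and column a private entry path with $\rho+1$ new vertices. Give each column a private exit path with $\rho+1$ new vertices. Reroute the edges of $W$ so that they leave from $s$ or the end of an exit path, and arrive at $t$ or the beginning of an entry path. This does not affect reachability.

Group the path vertices by their fibre and their position on the path. Pad $s$ and $t$ with isolated vertices to make two more groups of size $w$. Together with the fibres, this gives $2N+3N(\rho+1)+2$ *layers* of size $w$. Call a layer *outer* if it contains $s$, $t$, beginnings of entry paths, or ends of exit paths.

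Place the layers as intervals in a fixed way, each followed by $\rho$ buffer intervals of $w$ isolated vertices. There are $k\le7(\rho+1)^2N$ intervals. Given $n$, let $w$ be the largest multiple of $M$ with $kw\le n$, and add the remaining elements to the last buffer. For large $n$ we have $n\le2kw$, and the span is at most $w$.

Let $\Gamma$ join the following pairs:

- consecutive intervals;
- fibres that are adjacent in the base;
- successive layers along entry and exit paths;
- any two outer layers.

Every network is now laid out on $\Gamma$. Crossing a group of buffers takes $\rho+1$ steps, and so does following an entry or exit path. Hence each fibre is at distance greater than $\rho$ from every outer layer. Moreover, fibres within distance $\rho$ in $\Gamma$ are within distance $\rho$ in the base.

Apply Lemma 2.3 and fix $X_1,\dots,X_c$. If $\Gamma_i$ contains a fibre, then $\theta_i$ and its negation are tests. Otherwise $\theta_i$ depends only on $W$.

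Suppose the sentence defines reachability at size $n$. Then each choice of $X_1,\dots,X_c$, together with truth values for $\theta_1,\dots,\theta_r$ that make $\varphi$ true, gives a certificate. These certificates cover all positive networks. Their number is at most $2^{cn+r}$, which is at most $2^{bNw}$ for large $n$. ∎

The point is that $\rho$ and $b$ do not depend on the base.

## 4. The Random Network

In this section we define a random positive network, and derive a condition that it must satisfy whenever a certificate covers it.

### 4.1 Outline for Proof of Non-Definability

We order the columns by random labels that are not part of the input. The path from $s$ to $t$ visits the columns in this order. A row on the path has one forward edge and $\Delta-1$ backward edges. The forward edge is determined by one *secret* digit in the label of each of its columns.

If the tests allow the forward edge to be redirected backwards, with the earlier rows of the path left intact, then $s$ is trapped. Section 5 shows that the tests must allow many redirections. Avoiding a trap therefore confines the secrets at a node $v$ to a small set.

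Section 6 shows that the secrets remain hard to confine after we condition on the corresponding events at earlier nodes. The probabilities can then be multiplied over all nodes. For large $\Delta$, the product is too small for $2^{bNw}$ certificates to suffice.

### 4.2 Definition of the Random Network

Enumerate $V$ as $v_1,\dots,v_N$. Cut the set $[L]$ of *levels* into consecutive *bands* of sizes $K_1,\dots,K_N$, and assign the $i$-th band to $v_i$. Each level $j$ has a positive integer $D_j$. These parameters will be chosen in Section 7, independently of $w$. We always take $w$ to be a multiple of
$$M=\prod_{i=1}^NK_i\cdot\prod_{j=1}^L(\Delta D_j).$$
The *columns of $v$* are the $\Delta w$ columns in the fibres adjacent to $v$.

**Definition 4.1** (Labels, keys and secrets). Make the following choices uniformly and independently.

1. Each column $a$ gets a *label* $x(a)=(z_1,d_1,\dots,z_L,d_L)$, with $z_j\in\{0,\dots,\Delta-1\}$ and $d_j\in[D_j]$.
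2. For each $v\in V$, each column $a$ of $v$ gets a level $j_v(a)$ in the band of $v$.

With $j=j_v(a)$, the *key* and the *secret* of $a$ for $v$ are
$$\kappa_v(a)=(j;\ z_1,d_1,\dots,z_{j-1},d_{j-1};\ d_j),\qquad \zeta_v(a)=z_j .$$
The last entry of a key is its *time*, and the rest is its *family*. The column $a$ is *high for $v$* if $\zeta_v(a)=\Delta-1$. We write $x_v,j_v,\kappa_v,\zeta_v$ for the corresponding vectors indexed by the columns of $v$.

Call $v$ *balanced* if, in each adjacent fibre, every possible key for $v$ occurs exactly its expected number of times.

**Definition 4.2** (Random network). Given the labels and levels, choose the $\pi_v$ independently. If $v$ is balanced, choose $\pi_v$ uniformly subject to the condition that the columns of each row share a key. This key is then the key of the row. Otherwise choose $\pi_v$ uniformly without restriction.

A row of a balanced node $v$ is *proper* if exactly one of its columns is high for $v$. That column is its *head*. For each column that is a head, select the first row with this head in a fixed enumeration. The selected rows are *active*.

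List the columns as $a_1,\dots,a_{Nw}$ in lexicographic order of labels, breaking ties in a fixed way, and put $a_0=s$. For each $i\in[Nw]$, the wiring $W$ has one edge from $a_{i-1}$. It goes to the active row with head $a_i$ if there is one, and to $a_i$ otherwise. Finally, $W$ has an edge from $a_{Nw}$ to $t$.

The network $G(\pi,W)$ is always positive. In a proper row, all the other columns precede the head.

**Lemma 4.3** (Active rows). *With probability at least $\frac1{10}(w+1)^{-MN}$, all nodes of $V$ are balanced and at least $Nw/10$ rows are active.*

*Proof.* The label of a column, together with its $\Delta$ levels, is uniform on a set whose size divides $M$. Consider the event that these values are exactly equidistributed in every column fibre. For one fibre, this is the most likely of at most $(w+1)^M$ frequency vectors. So the event has probability at least $(w+1)^{-MN}$. It implies that all nodes are balanced.

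Fix labels and levels in this event. Since the bands are disjoint, a fraction $1-(1-1/\Delta)^\Delta\ge1-1/e$ of the columns are high for some node. Take such a column $a$ and such a node $v$.

The other columns in the row of $v$ containing $a$ are independent. Each is uniform among the columns with the same key in its fibre, and exactly a fraction $1/\Delta$ of these are high. Hence the row is proper with probability $(1-1/\Delta)^{\Delta-1}\ge1/e$.

The number of active rows equals the number of distinct heads. Its expectation is at least $(1-1/e)Nw/e>Nw/5$, and it never exceeds $Nw$. It is therefore at least $Nw/10$ with probability at least $1/10$. ∎

Let $\eta_v$ consist of the bijections on the base edges that are not incident with $v$ and have both ends within distance $2\rho$ of $v$.

**Lemma 4.4** (Independence). *Let $v\in V$.*

1. *Given $x_v$, the pair $(j_v,\pi_v)$ is independent of the collection of all labels and all pairs $(j_{v'},\pi_{v'})$ with $v'\ne v$.*
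2. *The variable $\eta_v$ is independent of $(x_v,j_v,\pi_v)$.*

*Proof.* The first point holds by construction.

By the girth assumption, the edges defining $\eta_v$ form a forest. Each tree contains exactly one neighbour of $v$, which we take as its root. The joint law of labels, levels and bijections is invariant under renaming the elements of any fibre.

Renaming the fibres of non-root nodes of the forest leaves $(x_v,j_v,\pi_v)$ unchanged. Working outwards from the roots, we can choose such a renaming that carries any given value of $\eta_v$ to any other. Hence $\eta_v$ is uniform given $(x_v,j_v,\pi_v)$. ∎

### 4.3 Moves and Traps

Fix a certificate. Let $\mathcal A_v$ be the set of connections that pass those of its tests whose scope contains $v$. Membership in $\mathcal A_v$ depends only on the bijections inside the ball of radius $\rho$ around $v$.

**Definition 4.5** (Moves and the event $\mathcal E_v(S)$). Let $v$ be balanced, and let $u,u'$ be rows of $v$. We call $u'$ a *later sibling* of $u$ if it has the same family and a greater time.

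For $y$ adjacent to $v$, we write $u\to_yu'$ if $u'$ is a later sibling of $u$ and some $\pi'\in\mathcal A_v$ satisfies both conditions below:

- $\pi'_{vy}(u)=\pi_{vy}(u')$;
- $\pi'$ differs from $\pi$ only in the values of $\pi_{vy}$ at $u$ and at later siblings of $u$.

For a set $S$ of rows of $v$, the event $\mathcal E_v(S)$ says:

1. $v$ is balanced, $\pi\in\mathcal A_v$, and all rows in $S$ are proper;
2. if $u\in S$ has its head in the fibre of $y$ and $u\to_yu'$, then $\pi_{vy}(u')$ is high for $v$.

This event is determined by $\kappa_v$, $\zeta_v$ and the bijections inside the ball of radius $\rho$ around $v$.

**Lemma 4.6** (Trap Lemma). *If the certificate covers $G(\pi,W)$, the node $v$ is balanced, and all rows in $S$ are active, then $\mathcal E_v(S)$ holds.*

*Proof.* The first condition is immediate. Suppose that the second fails for a move $u\to_yu'$, witnessed by $\pi'$. Tests whose scope omits $v$ are unaffected by the change, so the certificate also covers $G(\pi',W)$.

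Let $a_i$ be the head of $u$. Let $\Omega$ consist of $a_0,\dots,a_{i-1}$ and the active rows whose heads are among $a_1,\dots,a_i$. Heads and activity here refer to the original network. No edge of $W$ leaves $\Omega$.

An active later sibling of $u$ has its head after $a_i$. Indeed, if $j$ is their level, the two heads agree up to and including $z_j$, and the sibling has greater $d_j$. Thus the rows of $\Omega$ other than $u$ keep their columns, all of which lie in $\Omega$.

The new column of $u$ has the same family as $a_i$ and is not high, so it precedes $a_i$. The other columns of $u$ also precede $a_i$.

Hence no edge of $G(\pi',W)$ leaves $\Omega$. Since $s\in\Omega$ and $t\notin\Omega$, this covered network is not positive, a contradiction. ∎

## 5. Moves in Large Sets of Bijections

In this section we show that moves are plentiful. We first prove a statement about bijections alone, and then apply it to the random network.

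**Definition 5.1** (Rigid pair). Let $R,R'$ be sets of size $m$, let $A$ be a set of bijections $R\to R'$, and let $D$ divide $m$. A *schedule* is a map $d:R\to[D]$ that takes each value $m/D$ times.

Given $\sigma\in A$ and a schedule $d$, write $u\to u'$ if $d(u')>d(u)$ and some $\sigma'\in A$ satisfies
$$\sigma'(u)=\sigma(u'),\qquad \sigma'(g)=\sigma(g)\quad\text{for all }g\ne u\text{ with }d(g)\le d(u).$$
A *move matching* is an injective partial map $f:R\to R$ with $u\to f(u)$ throughout its domain. The pair $(\sigma,d)$ is *$\varepsilon$-rigid* if $\sigma\in A$ and every move matching has domain of size less than $(1-\varepsilon)m$.

**Theorem 5.2** (Rigid pairs are rare). *Fix $0<\varepsilon<1$ and $D$. For all sufficiently large multiples $m$ of $D$, the following holds for every $A$. If $\sigma$ is uniform among all bijections $R\to R'$ and $d$ is an independent uniform schedule, then*
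$$\Pr[(\sigma,d)\text{ is }\varepsilon\text{-rigid}]\le(16D^{-\varepsilon/2})^m .$$

*Proof.* Given $\sigma\in A$ and $Z\subseteq R'$, we define a set $F(T)$ for each $T\subseteq R$. It consists of the elements $u\notin T$ such that:

- $\sigma(u)\notin Z$;
- every $\sigma'\in A$ that agrees with $\sigma$ outside $T\cup\{u\}$ and has $\sigma'(u)\notin Z$ satisfies $\sigma'(u)=\sigma(u)$.

The set $F(T)$ can only shrink as $T$ grows.

Suppose $(\sigma,d)$ is $\varepsilon$-rigid. By the defect form of Hall's theorem, there is $X\subseteq R$ whose set $X^+$ of $\to$-successors satisfies $|X^+|<|X|-\varepsilon m$. Put $Z=\sigma(X^+)$ and $U=\{u\in X:\sigma(u)\notin Z\}$. Then
$$|U|>\varepsilon m,\qquad u\in F(\{g:d(g)>d(u)\})\quad\text{for all }u\in U. \tag{1}$$
To check the second assertion, let $\sigma'\in A$ differ from $\sigma$ only at $u$ and at elements of greater time. If $\sigma'(u)\ne\sigma(u)$, then $\sigma'(u)=\sigma(u')$ for some $u'$ of greater time. So $u\to u'$, and $\sigma'(u)\in Z$.

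We now fix $Z$ and bound the probability that $\sigma\in A$ and some $U$ satisfies (1). A *chain* for $\sigma$ is a sequence $u_1,\dots,u_\ell$ with $u_i\in F(\{u_1,\dots,u_{i-1}\})$ for all $i$. Put $k=\lceil\varepsilon m/2\rceil$.

*Case 1: $\sigma$ has a chain of length $k$.* Let $T=\{u_1,\dots,u_k\}$ be its set of elements. Suppose that $\sigma'\in A$ also has a chain with set $T$, and agrees with $\sigma$ outside $T$. Then $\sigma'(T)$ avoids $Z$. The definition of $F$ gives $\sigma'(u_i)=\sigma(u_i)$ successively for $i=k,\dots,1$.

Thus $\sigma$ is determined by the unordered set $T$ and its restriction to $R\setminus T$. There are at most $2^m\,m!/k!$ possibilities. This case has probability at most $2^m/k!$.

*Case 2: $\sigma$ has no chain of length $k$.* Fix $\sigma$, and let $d,U$ satisfy (1). Build a chain in phases $i=D,\dots,1$. In phase $i$, keep appending elements of time $i$ for as long as this yields a chain.

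Let $T$ be the final set, so that $|T|<\varepsilon m/2$. The set reached at the end of phase $i$ is $T_i=\{g\in T:d(g)\ge i\}$.

Take $u\in U\setminus T$. By (1) and monotonicity, $u\in F(T_i)$ for every $i>d(u)$. Since phase $d(u)$ ended, $u\notin F(T_{d(u)})$. Therefore
$$d(u)=\max\{i:u\notin F(T_i)\}.$$
It follows that $d$ is determined by $T$, $U$ and its values outside $U\setminus T$. Since $|U\setminus T|>\varepsilon m/2$, there are at most $4^mD^{m-\varepsilon m/2}$ such schedules. The total number of schedules is at least $D^m/(m+1)^D$.

Adding the two cases and summing over $Z$, we obtain the bound
$$\frac{4^m}{k!}+8^m(m+1)^DD^{-\varepsilon m/2}.$$
For large $m$ this is at most $(16D^{-\varepsilon/2})^m$. ∎

We return to the random network and put $\varepsilon=1/(20\Delta)$. If $j$ is in the band of $v_i$, each family of level $j$ has probability
$$p_j=\Bigl(K_i\prod_{\ell<j}(\Delta D_\ell)\Bigr)^{-1}.$$
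This number does not depend on $D_j$. So, for any $C>0$, a sufficiently large $D_j$ satisfies
$$(16D_j^{-\varepsilon/2})^{p_j}\le2^{-C-1}. \tag{2}$$

**Lemma 5.3** (Few admissible secrets). *Suppose that (2) holds throughout the band of $v$, and let $w$ be sufficiently large. Fix any certificate and any set $S$ of rows of $v$. There is a set of exceptional values of $(\eta_v,\kappa_v,\pi_v)$, of probability at most $2^{-Cw}$, with the following property. For every other value, $\mathcal E_v(S)$ holds for at most a fraction $\Delta^{w/20-|S|}$ of the vectors $\zeta_v$.*

*Proof.* Call a value exceptional if $v$ is balanced, $\pi\in\mathcal A_v$, and, for some $y$ and some family, the relation $\to_y$ has no move matching defined on at least a fraction $1-\varepsilon$ of the rows of that family.

Condition on $v$ being balanced. Every balanced arrangement of column keys is equally likely and admits the same number of choices for $\pi_v$. Equivalently, the row keys are a uniform arrangement with the prescribed frequencies, and the $\Delta$ bijections at $v$ are uniform, independent of each other and of the row keys. By Lemma 4.4, $\eta_v$ is independent of all these.

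Fix $y$ and a family of level $j$. Let $R$ be its set of $p_jw$ rows. Condition further on:

- $\eta_v$ and the family of every row of $v$;
- the other $\Delta-1$ bijections at $v$;
- the values of $\pi_{vy}$ outside $R$.

This determines $R'=\pi_{vy}(R)$. It also determines the set $A$ of bijections $R\to R'$ that give membership in $\mathcal A_v$. The restriction of $\pi_{vy}$ to $R$ is still uniform, and the times on $R$ form an independent uniform schedule.

By Theorem 5.2 and (2), this choice of $y$ and family makes the value exceptional with probability at most $2^{-(C+1)w}$. The number of choices does not depend on $w$, so the total probability is at most $2^{-Cw}$ for large $w$.

Now fix a non-exceptional value. We may assume that $v$ is balanced and $\pi\in\mathcal A_v$, since otherwise $\mathcal E_v(S)$ fails. For each $y$, combine the matchings of all families into a move matching $f_y$ that is undefined on at most $\varepsilon w$ rows. Let $S'$ consist of the rows of $S$ on which all the $f_y$ are defined. Then $|S'|\ge|S|-w/20$.

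Reveal a uniform vector $\zeta_v$ row by row, in order of nondecreasing time. Whenever a row $u\in S'$ turns out to be proper, with head in the fibre of $y$, mark the column $\pi_{vy}(f_y(u))$. Its secret has not yet been revealed. Different rows mark different columns, since each $f_y$ is injective.

For $\mathcal E_v(S)$ to hold, $|S'|$ columns must be marked, and each must turn out to be high. This has probability at most $\Delta^{-|S'|}$. ∎

## 6. An Inequality for the Secret Digits

In this section we show that separate conditions on $x_v$ and on $\pi_v$ cannot concentrate the secrets in a small set, unless those conditions are extremely unlikely. A key reveals a random prefix of a label and hides the next digit, as in the augmented index problem of communication complexity [11].

Identify $\{0,\dots,\Delta-1\}$ with $\mathbb Z_\Delta$. Choose $\delta=\delta(\Delta)>0$ so small that, for every $m$, at most $2^{m/\Delta}$ vectors of $\mathbb Z_\Delta^m$ have fewer than $\delta m$ nonzero entries. This is possible by the usual entropy bound on binomial sums.

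**Lemma 6.1** (Secret digits). *Let the band of $v$ have size $K$, and put $m=\Delta w$. Let $\alpha=\alpha(x_v)$ and $\beta=\beta(\pi_v)$ take values in $[0,1]$. Let $H=H(\kappa_v,\pi_v)\subseteq\mathbb Z_\Delta^m$ always have size at most $\gamma\Delta^m$. Then*
$$\mathbb E[\alpha\beta\,\mathbf 1(\zeta_v\in H)]\le2^w\gamma\,\mathbb E[\alpha\beta]+(2K^{-\delta})^{m/2}.$$

*Proof.* We omit the subscript $v$. Given $\kappa$, the vector $\zeta$ is uniform, and $\pi$ is independent of $x$. With $\omega=\exp(2\pi\mathrm i/\Delta)$, take the Fourier expansion
$$f_\kappa(\zeta)=\mathbb E[\alpha\mid\kappa,\zeta]=\sum_{\xi\in\mathbb Z_\Delta^m}\widehat f_\kappa(\xi)\,\omega^{\xi\cdot\zeta}.$$
For a set $I$ of columns, let $f^I$ be the sum of the terms in which $\xi$ has support exactly $I$. Put
$$f^{\rm low}=\sum_{|I|<\delta m}f^I,\qquad f^{\rm high}=\sum_{|I|\ge\delta m}f^I .$$

Since $f_\kappa\ge0$, we have $|\widehat f_\kappa(\xi)|\le\widehat f_\kappa(0)=\mathbb E[\alpha\mid\kappa]$. By the choice of $\delta$,
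$$|f^{\rm low}|\le2^w\,\mathbb E[\alpha\mid\kappa]. \tag{3}$$

For a fixed level vector $j$, both $\kappa$ and $\zeta$ are functions of $x$. In the space of functions of the uniform variable $x$, let $\mathcal L_{j,I}$ be spanned by the functions $g(\kappa)\omega^{\xi\cdot\zeta}$, where $g$ is arbitrary and $\xi$ has support $I$. For this $j$, the function $f^I$ is the orthogonal projection of $\alpha$ onto $\mathcal L_{j,I}$.

Suppose $j(a)<j'(a)$ for some $a\in I$. Functions in $\mathcal L_{j,I}$ do not depend on the digit $z_{j'(a)}$ of $x(a)$. Functions in $\mathcal L_{j',I}$ have mean zero over that digit. Hence these two spaces are orthogonal.

Fix $j$ outside $I$. The $K^{|I|}$ choices of $j$ on $I$ give pairwise orthogonal spaces. By Bessel's inequality, the squared norms of the projections sum to at most $\mathbb E[\alpha^2]\le1$. Averaging over $j$ gives $\mathbb E|f^I|^2\le K^{-|I|}$. The $f^I$ for different $I$ are orthogonal, so
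$$\mathbb E|f^{\rm high}|^2\le2^mK^{-\delta m}. \tag{4}$$

By conditional independence and (3),
$$
\mathbb E[\alpha\beta\,\mathbf 1(\zeta\in H)]
=\mathbb E[f_\kappa(\zeta)\,\beta\,\mathbf 1(\zeta\in H)]
\le2^w\gamma\,\mathbb E\bigl[\mathbb E[\alpha\mid\kappa]\,\beta\bigr]+\mathbb E|f^{\rm high}| .
$$
The first expectation on the right equals $\mathbb E[\alpha\beta]$. The second is at most $(2K^{-\delta})^{m/2}$, by (4) and the Cauchy–Schwarz inequality. ∎

The error term does not depend on the numbers $D_j$ or on the other bands. This allows us to choose the parameters one after another.

## 7. Main Theorem

In this section we fix the parameters and multiply the estimates over the nodes of the base.

Given $\rho$ and $b$, take a base of degree
$$\Delta=2^{20(b+5)},$$
and put $C=(b+2)N+2$. We treat the bands in order.

Suppose that the parameters of the first $i-1$ bands are fixed. The *history before $v_i$* is the list of vectors $(\kappa_{v_\ell},\zeta_{v_\ell})$ for $\ell<i$. It involves only digits of earlier bands. So it has at most $Q_i^{\Delta w}$ values, for a constant $Q_i$ that is already determined. Choose $K_i$ with
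$$Q_i\,(2K_i^{-\delta})^{1/2}\le2^{-C}. \tag{5}$$
Then choose the $D_j$ in the $i$-th band, in increasing order of $j$, so that (2) holds.

**Lemma 7.1** (One step). *Let $w$ be sufficiently large. Fix any certificate and, for each $i$, any set $S_i$ of rows of $v_i$. Put $P_0=1$ and*
$$P_i=\Pr[\mathcal E_{v_1}(S_1)\cap\dots\cap\mathcal E_{v_i}(S_i)].$$
*Then, for every $i\in[N]$,*
$$P_i\le2^w\Delta^{w/20-|S_i|}\,P_{i-1}+2^{1-Cw}.$$

*Proof.* Write $v=v_i$ and $\gamma=\Delta^{w/20-|S_i|}$. Condition on $\eta_v=\eta$. By Lemma 4.4(2), this does not change the law of $(x_v,j_v,\pi_v)$.

Call an earlier event $\mathcal E_{v_\ell}(S_\ell)$ *near* if $v_\ell$ is within distance $\rho$ of $v$, and *far* otherwise. The near events are determined by the history, $\eta$ and $\pi_v$. The far events are determined by the history and the bijections on edges not incident with $v$.

For each value $h$ of the history, define
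$$\alpha_h(x_v)=\Pr[\text{the history is }h\text{ and all far events hold}\mid x_v,\eta].$$
Let $\beta_h(\pi_v)$ be the indicator that all near events hold when evaluated on $h,\eta,\pi_v$. By Lemma 4.4(1), the conditional probability of all earlier events is $\sum_h\mathbb E[\alpha_h\beta_h]$.

Let $H(\kappa_v,\pi_v)$ be empty if $(\eta,\kappa_v,\pi_v)$ is exceptional. Otherwise let it be the set of $\zeta_v$ for which $\mathcal E_v(S_i)$ holds. By Lemma 5.3, it has density at most $\gamma$.

Again by Lemma 4.4(1), the conditional probability that the first $i$ events hold with a non-exceptional value is $\sum_h\mathbb E[\alpha_h\beta_h\mathbf 1(\zeta_v\in H)]$. Lemma 6.1 bounds this by
$$2^w\gamma\sum_h\mathbb E[\alpha_h\beta_h]+Q_i^{\Delta w}(2K_i^{-\delta})^{\Delta w/2}.$$
By (5), the last term is at most $2^{-Cw}$. Average over $\eta$, and add the probability of an exceptional value, which is at most $2^{-Cw}$. ∎

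**Theorem 7.2** (No small cover). *For the base chosen above and every sufficiently large multiple $w$ of $M$, the positive networks of width $w$ cannot be covered by $2^{bNw}$ certificates.*

*Proof.* Suppose they can. There are at most $2^{Nw}$ possible sets of active rows. By Lemma 4.3, there are a certificate and sets $S_1,\dots,S_N$, with $\sum_i|S_i|\ge Nw/10$, such that the following hold together with probability at least $2^{-(b+2)Nw}$:

- all nodes of $V$ are balanced;
- the active rows of $v_i$ are exactly $S_i$, for every $i$;
- the certificate covers the random network.

By Lemma 4.6, $P_i\ge2^{-(b+2)Nw}$ for all $i$. The choice of $C$ then gives $2^{1-Cw}\le P_i/2$. Hence Lemma 7.1 yields
$$P_i\le4^w\Delta^{w/20-|S_i|}P_{i-1}.$$
Multiplying these inequalities, we obtain
$$2^{-(b+2)Nw}\le P_N\le4^{Nw}\Delta^{-Nw/20}=2^{-(b+3)Nw},$$
a contradiction. ∎

**Theorem 7.3** (Directed reachability with order). *Let the built-in relations consist of the linear order and any finitely many further relations of span $o(n)$. Every monadic NP sentence fails to define directed reachability at all sufficiently large sizes. In particular, directed reachability is not in monadic NP on linearly ordered graphs.*

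*Proof.* Suppose a sentence defines reachability at infinitely many sizes. Take $\rho,b$ from Lemma 3.3, and choose the base and $M$ as above. Lemma 3.3 gives covers by at most $2^{bNw}$ certificates for arbitrarily large multiples $w$ of $M$. This contradicts Theorem 7.2. ∎

### 7.1 Connectivity with Relations of Sublinear Span

In this subsection we obtain the same conclusion for connectivity of undirected graphs. We use the following theorem of Raz and Spieker [12]. Suppose two players each hold a perfect matching between two sets of size $w$. The nondeterministic communication complexity of deciding that their union is a Hamiltonian cycle is $\Omega(w\log\log w)$. Equivalently, the set of pairs $(\sigma,\tau)$ of permutations of $[w]$ such that $\tau\sigma$ is a $w$-cycle cannot be written as a union of fewer than $2^{\Omega(w\log\log w)}$ product sets.

**Theorem 7.4** (Connectivity). *Connectivity is not in monadic NP with a built-in linear order and further relations of span $o(n)$.*

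*Proof.* Suppose $\exists X_1\dots\exists X_c\,\varphi$ defines connectivity, with $\varphi$ of rank $q$. Put $\rho=2^q$.

Take layers $F_1,\dots,F_{2\rho+4}$ of size $w$, and join cyclically consecutive layers by matchings. Use $\sigma$ from $F_1$ to $F_2$, use $\tau$ from $F_{\rho+3}$ to $F_{\rho+4}$, and use the identity elsewhere. Place the layers in $[n]$, with buffers as in Lemma 3.3, so that $n=O(w)$. Join each buffer vertex to its predecessor in the order. The resulting graph is connected exactly when $\tau\sigma$ is a $w$-cycle.

Let the frame join consecutive intervals and cyclically consecutive layers. No set of diameter at most $\rho$ meets both $\{F_1,F_2\}$ and $\{F_{\rho+3},F_{\rho+4}\}$. Thus, for fixed $X_1,\dots,X_c$, each statement $\theta_i$ of Lemma 2.3 depends on at most one of $\sigma$ and $\tau$.

The accepted pairs therefore form a union of at most $2^{cn+r}=2^{O(w)}$ product sets. This contradicts the theorem of Raz and Spieker. ∎

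**Remark 7.5** (The bound on the span). Extending either theorem to span at most $\lambda n$, for a fixed $0<\lambda<1$, would extend it to arbitrary built-in relations.

Indeed, cut $[n]$ into boundedly many blocks of length $\ell=\lfloor\lambda n\rfloor$, the last possibly shorter. Supply predicates for the blocks and the graph of the shift $g\mapsto g+\ell$. For each original relation and each tuple of block numbers, supply the corresponding part of that relation, translated into the first block. These relations have span at most $\ell$, and the original relations are first-order definable from them.

## 8. Conclusion

Theorem 7.3 shows that the separation of directed from undirected reachability, due to Ajtai and Fagin, holds on ordered graphs. It holds even with arbitrary additional relations of sublinear span, and Theorem 7.4 gives the same extension for connectivity. The case of arbitrary built-in relations, which for connectivity is the conjecture of Fagin, Stockmeyer and Vardi, is not resolved here.
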